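\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[KPZ exponents for general weights]{KPZ exponents for last passage percolation with general weights in a quadrant and a half-quadrant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider last passage percolation on a planar Poisson process whose points carry i.i.d.\ weights with an arbitrary bounded law. We prove that the fluctuation exponent is $1/3$ and the wandering exponent is $2/3$. Up to powers of $\log n$, the passage time across a square of side $n$ has variance $n^{2/3}$, its mean falls short of the linear term by $n^{1/3}$, and geodesics wander a distance $n^{2/3}$. In a half-quadrant whose boundary does not pin the geodesics, we obtain the exponent $1/3$ off the diagonal and the corresponding upper bound on the diagonal. The proof uses neither exact formulas nor invariant measures. It rests on an identity that writes the variance as the integral of a positive quantity attached to the places where two parallel geodesics meet.
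\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Baik, Barraquand, Corwin and Suidan \cite{BBCS} found the limit laws of last passage percolation (LPP) in a half-quadrant with exponential weights. When the boundary does not pin the geodesics, these laws live on the scale $n^{1/3}$, and they are expected to be universal. The first thing such universality requires is that the exponent $1/3$ survive a change of the weight distribution. To our knowledge this has been open, with or without a boundary, for every planar LPP model with i.i.d.\ weights other than the solvable ones. We prove it here for the Poisson version of the model, for all bounded weights.

\begin{definition}[Poisson LPP with general weights]
Let $\nu$ be a probability measure on $(0,\infty)$ with bounded support. After scaling, we assume that the largest point of the support is $1$. Let $\Pi$ be a Poisson process of unit intensity on $\R^2$ whose points carry independent weights of law $\nu$. Write $z<z'$ if both coordinates of $z$ are smaller than those of $z'$. A \emph{chain} from $a$ to $b$ is a possibly empty sequence of points of $\Pi$ with $a<z_1<\dots<z_k<b$. The \emph{passage time} $L(a,b)$ is the largest total weight of such a chain, and a chain attaining it is a \emph{geodesic}. We set
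$$L_n=L\big((0,0),(n,n)\big),\qquad \gamma=\lim_{n\to\infty}\EE L_n/n\in(0,2].$$
\end{definition}

For $\nu=\delta_1$ this is the Poissonized form of Ulam's problem. In general $L_n$ is the weight of the heaviest increasing subsequence of a random permutation of Poisson size with i.i.d.\ weights.

\begin{definition}[Half-quadrant model]
Keep the points $(u,v)$ of $\Pi$ with $u>v$. Add an independent Poisson process of intensity $\alpha\geqslant0$ on the diagonal, with i.i.d.\ positive weights of a bounded law $\nu'$. Let $H(n,m)$, $n\geqslant m$, be the passage time from $(0,0)$ to $(n,m)$ in this configuration. The boundary is \emph{unpinned} if $\lim_{n}\EE H(n,n)/n=\gamma$.
\end{definition}

The limit is always at least $\gamma$ (see Section \ref{sec:half}). It is nondecreasing and Lipschitz in $\alpha$, so the unpinned values form an interval $[0,\alpha_c]$, which includes the critical point.

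\subsection{Previous results}
The exponents $1/3$ and $2/3$ were predicted in \cite{KPZ}. For $\nu=\delta_1$ they were proved by Baik, Deift and Johansson \cite{BDJ} and Johansson \cite{Joh}, and the half-quadrant model was solved by Baik and Rains \cite{BR}. For solvable half-space models the full scaling limit is now known \cite{Zha,DZ,Chen}.

The model with general $\nu$ was studied by Cator and Pimentel \cite{CP1,CP2}, who constructed its semi-infinite geodesics, Busemann functions and invariant measures. For models of this kind, the classical upper bounds on the fluctuation and wandering exponents are $\chi\leqslant1/2$ and $\xi\leqslant3/4$, and the known lower bounds are also far from the predictions \cite{NP,Wut,HN}. The relation $\chi=2\xi-1$ was proved for first passage percolation, assuming that the exponents exist in a strong sense, by Chatterjee \cite{Cha} and Auffinger and Damron \cite{AD}.

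\subsection{Previous methods}
One route to the exponents is the asymptotic analysis of determinantal or Pfaffian formulas, as in \cite{BDJ,BR,BBCS}. A second route, due to Cator and Groeneboom \cite{CG} and Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS}, expresses the variance of a stationary model through the exit point of its geodesic. It needs an explicit product invariant measure, and none is known for general $\nu$.

\subsection{Our methods and new results}
Let $G_y$ be the passage time from $(y,-y)$ to $(n+y,n-y)$. We compute the derivative of $\operatorname{Cov}(G_0,G_y)$ in $y$ by sliding one extra point through the configuration. The terms created when this point passes another point cancel in pairs. What is left has a sign, because the model is planar. The result (Proposition \ref{prop:id}) is
\begin{equation}\label{eq:var}
\Var L_n=\int_0^n \EE\,\omega_{0,y}\,dy,
\end{equation}
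where $\omega_{0,y}\geqslant0$ is carried by the places where nearly optimal chains for $G_0$ and $G_y$ join or separate. A local modification of the configuration shows that $\EE\,\omega_{0,y}$ behaves, up to logarithms, like the probability that the two geodesics meet. This gives the missing relation $2\chi=\xi$. The curvature of the limit shape, which is known here by symmetry, gives $\chi=2\xi-1$.

Identity \eqref{eq:var} takes the place of the variance formula of \cite{CG,BCS}. Gaussian integration by parts has been used for related purposes in solvable continuum models by Pimentel \cite{Pim}, Gu and Komorowski \cite{GK}, and Gu and Quastel \cite{GQ}. The last paper suggested applying the identity to nonlinear test functions. Our use of curvature follows \cite{NP,Joh}, and the comparison of increments in Section \ref{sec:lower} is in the spirit of \cite{CP2}.

\subsection{Other models related to KPZ growth}
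The exponents are known for some non-solvable particle systems and interacting diffusions that have product invariant measures \cite{BKS,LNS}. For planar first passage percolation on the lattice, there has been recent progress on qualitative questions about geodesics and the limit shape \cite{OAI}.

\subsection{Main results}
Draw each geodesic for $L_n$ as a polygonal curve, and take the maximum of $|u-v|/2$ over its points $(u,v)$. Let $W_n^-$ and $W_n^+$ be the smallest and largest values of this maximum over all geodesics.

\begin{theorem}\label{thm:main}
For every $\nu$ there is a constant $C$ such that the following hold for all large $n$.
\begin{enumerate}
\item $n^{2/3}(\log n)^{-C}\leqslant \Var L_n\leqslant n^{2/3}(\log n)^{C}$.
\item $n^{1/3}(\log n)^{-C}\leqslant \gamma n-\EE L_n\leqslant n^{1/3}(\log n)^{C}$.
\item $n^{2/3}(\log n)^{-C}\leqslant \EE W_n^-\leqslant \EE W_n^+\leqslant n^{2/3}(\log n)^{C}$.
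\item With probability at least $1-e^{-(\log n)^2}$ we have $|L_n-\gamma n|\leqslant n^{1/3}(\log n)^C$ and $W_n^+\leqslant n^{2/3}(\log n)^C$. Every interval of length $n^{1/3}(\log n)^{-C}$ contains $L_n$ with probability less than $4/5$.
\end{enumerate}
\end{theorem}

The next theorem is the counterpart, at the level of exponents, of the one-point results of \cite{BBCS} in the unpinned regime.

\begin{theorem}\label{thm:half}
Suppose that the boundary is unpinned, and fix $\kappa\in(0,1)$. There is a constant $C$ such that the following hold for all large $n$.
\begin{enumerate}
\item $\EE|H(n,n)-\gamma n|\leqslant n^{1/3}(\log n)^C$. If $\alpha=0$, then also $\gamma n-\EE H(n,n)\geqslant n^{1/3}(\log n)^{-C}$.
\item With probability at least $1-e^{-(\log n)^3}$,
$$\big|H(n,\kappa n)-L\big((0,0),(n,\kappa n)\big)\big|\leqslant(\log n)^C.$$
Consequently $n^{2/3}(\log n)^{-C}\leqslant\Var H(n,\kappa n)\leqslant n^{2/3}(\log n)^{C}$.
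\end{enumerate}
\end{theorem}

\begin{remark}
We do not identify limit laws, so the universality of the Tracy--Widom and crossover distributions of \cite{BBCS} remains open. We also do not bound $\Var H(n,n)$ from below. The proof uses the continuous symmetries of the Poisson process and does not cover lattice models.
\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:prelim} collects standard estimates on the scale $n^{1/2}$. Section \ref{sec:id} proves the covariance identity. Section \ref{sec:omega} bounds $\omega_{0,y}$ from above and below. Theorem \ref{thm:main} is proved in Section \ref{sec:exp} and Theorem \ref{thm:half} in Section \ref{sec:half}.

\section{Preliminary estimates}\label{sec:prelim}
Throughout, $n$ is large and $\lambda=\log n$. The constants $C,c>0$ depend only on the fixed parameters and may change from line to line.

\subsection{Coordinates and symmetries}
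The point $z=(u,v)$ has \emph{time} $t=(u+v)/2$ and \emph{position} $x=(u-v)/2$. We write $z=[x,t]$, and note that $du\,dv=2\,dx\,dt$. Distances are measured in the supremum norm in $(u,v)$. A chain from $a$ to $b$ is identified with the polygonal curve from $a$ to $b$ through its points. The segments of this curve are its \emph{steps}. Its position is a $1$-Lipschitz function of time, and \emph{slope} means $dx/dt$. A chain of weight greater than $L(a,b)-1$ is a \emph{near-geodesic}.

For $a\leqslant b$, let $\tau(a,b)$ be the square root of the area of the rectangle with corners $a$ and $b$. The law of $\Pi$ is invariant under translations and under $(u,v)\mapsto(\rho u,v/\rho)$. Hence $L(a,b)$ has the law of $L_{\tau(a,b)}$. Put $M(\tau)=\EE L_\tau$.

We say that $(u',v')$ is \emph{to the right} of $(u,v)$ if $u'\geqslant u$ and $v'\leqslant v$. Suppose that $a'$ is to the right of $a$, that $b'$ is to the right of $b$, and that $a<b'$ and $a'<b$. Then chains from $a$ to $b'$ and from $a'$ to $b$ must cross. Exchanging their tails gives
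\begin{equation}\label{eq:quad}
L(a,b)+L(a',b')\geqslant L(a,b')+L(a',b).
\end{equation}

We use the Mecke formula $\EE\sum_{z\in\Pi}f(z,\Pi)=\int\EE f(z,\Pi+z)\,dz$ and its version for several points \cite[Chapter 4]{LP}. Here $dz$ includes integration of the weight against $\nu$.

\begin{lemma}\label{lem:mean}
We have $M(\tau)\leqslant\gamma\tau$. For $0\leqslant\tau'<\tau$ we have $M(\tau)-M(\tau')\leqslant\gamma(\tau^2-\tau'^2)/\tau$. If $\tau-\tau'\geqslant1$, then $M(\tau)-M(\tau')\geqslant c(\tau-\tau')$.
\end{lemma}
\begin{proof}
Superadditivity gives the first claim. It also gives $M(\tau)-M(\tau')\geqslant\lfloor\tau-\tau'\rfloor M(1)$, which is the third. For the second, keep each point with probability $(\tau'/\tau)^2$ and rescale. The surviving part of a geodesic is a chain, so $M(\tau')\geqslant(\tau'/\tau)^2M(\tau)$.
\end{proof}

In particular, for $0\leqslant y\leqslant w\leqslant T/4$,
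\begin{equation}\label{eq:gap}
\EE\Big[L([0,0],[-w,T])+L([y,0],[w,T])-L([0,0],[w,T])-L([y,0],[-w,T])\Big]\leqslant \frac{Cwy}{T}.
\end{equation}
The variable in brackets is nonnegative by \eqref{eq:quad}. The same statements hold with time reversed.

\subsection{Regular configurations}
Let $\mathbb B=[-10n,10n]^2$. A configuration is \emph{$(A,\beta)$-regular} if
$$|L(a,b)-\gamma\tau(a,b)|\leqslant A\,(1+\tau(a,b))^\beta\qquad\text{for all $a\leqslant b$ in $\mathbb B$.}$$
Let $\cR_k$ be the event that $\Pi$ is $(k\lambda^5,1/2)$-regular and that every axis-parallel rectangle in $\mathbb B$ of area at most $1$ contains at most $k\lambda^5$ points.

\begin{lemma}\label{lem:rough}
$\PP(\cR_1^c)\leqslant e^{-\lambda^4}$.
\end{lemma}
\begin{proof}
Removing one point decreases $L_\tau$ by an amount in $[0,1]$, and these amounts sum to at most $L_\tau$. Thus $L_\tau$ is self-bounding. The inequality for such functions \cite[Theorem 6.12]{BLM}, applied to a binomial approximation of $\Pi$, gives
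\begin{equation}\label{eq:conc}
\PP\big(|L_\tau-M(\tau)|\geqslant s\big)\leqslant2\exp\big(-s^2/(2M(\tau)+s)\big).
\end{equation}
Rounding the position of a geodesic at time $\tau$ gives
\begin{equation}\label{eq:double}
L_{2\tau}\leqslant\max_{j\in\mathbb Z,\ |j|\leqslant\tau}\Big(L([0,0],[j,\tau+1])+L([j,\tau-1],[0,2\tau])\Big).
\end{equation}
Each passage time on the right has mean at most $M(\tau+1)\leqslant M(\tau)+C$. By \eqref{eq:conc}, $M(2\tau)-2M(\tau)\leqslant C\sqrt\tau\log\tau$ for $\tau\geqslant2$. Since
\begin{equation}\label{eq:tele}
\gamma\tau-M(\tau)=\sum_{k\geqslant0}2^{-k-1}\big(M(2^{k+1}\tau)-2M(2^k\tau)\big),
\end{equation}
we get $\gamma\tau-M(\tau)\leqslant C\sqrt\tau\log\tau$.

Now apply \eqref{eq:conc} with $s=\frac12\lambda^5(1+\tau)^{1/2}$ to all pairs of points in a grid of mesh $n^{-2}$. Each pair fails with probability at most $2e^{-c\lambda^5}$. Any rectangle in $\mathbb B$ lies between two grid rectangles, possibly degenerate, whose areas differ by $O(1/n)$. This gives regularity. The bound on the number of points follows from the same grid and the Poisson tail.
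\end{proof}

\begin{lemma}\label{lem:slope}
Fix $v_*<1$ and $\beta\in\{1/3,1/2\}$. Suppose that $\Pi$ is $(A,\beta)$-regular with $A\geqslant1$. Let $a<b$ in $\mathbb B$ span a time interval of length $T\geqslant1$, and let the segment $ab$ have slope $v\in[-v_*,v_*]$. Let $\pi$ be a chain from $a$ to $b$ of weight at least $L(a,b)-A$.
\begin{enumerate}
\item If $I$ is obtained from the time interval by repeated halving and $|I|\geqslant1$, then the mean slope $v_I$ of $\pi$ over $I$ satisfies $|v_I-v|\leqslant C(A|I|^{\beta-1})^{1/2}$.
\item The curve $\pi$ stays within distance $C\sqrt A\,T^{(1+\beta)/2}$ of the segment $ab$.
\item Every step of $\pi$ has length at most $CA^{1/(1-\beta)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L_I$ and $\tau_I=|I|\sqrt{1-v_I^2}$ be the values of $L$ and $\tau$ between the two ends of the part of $\pi$ over $I$. This part has weight at least $L_I-A-2$. If $I',I''$ are the halves of $I$, it has weight at most $L_{I'}+L_{I''}+3$. By regularity and the concavity of $\sqrt{1-v^2}$,
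$$\tfrac18|I|(v_{I'}-v_{I''})^2\leqslant\tau_I-\tau_{I'}-\tau_{I''}\leqslant CA|I|^\beta .$$
Summing over the nested intervals that contain a given one proves (1) and (2). If $|I|\geqslant CA^{1/(1-\beta)}$ with $C$ large, then (1) gives $|v_I|\leqslant(1+v_*)/2$. Regularity then forces the weight of $\pi$ over $I$ to exceed $2$, so the interior of $I$ contains the time of a point of $\pi$. This proves (3).
\end{proof}

Set $\ell=\lambda^{11}$. On $\cR_5$, every near-geodesic between two points of $\mathbb B$ with the same position has steps of length at most $\ell$.

\section{A covariance identity}\label{sec:id}
Fix $T\in(0,n]$. For $y\in\R$, let
$$a_y=[y,0],\qquad b_y=[y,T],\qquad G_y=L(a_y,b_y),\qquad D_y=\{z:a_y<z<b_y\}.$$

\subsection{Deficiencies}
For $z\in D_y\setminus\Pi$, define
$$\Delta_y(z)=G_y-L(a_y,z)-L(z,b_y)\geqslant0,$$
and put $\Delta_y=\infty$ outside $D_y$. Adding a point of weight $w$ at $z$ increases $G_y$ by $(w-\Delta_y(z))^+$. For a point $q\in\Pi\cap D_y$, let $\Delta_y(q)$ be $G_y$ minus the largest weight of a chain containing $q$. This is also the value of $\Delta_y$ just before and just after $q$, in the order $<$. Applying \eqref{eq:quad} twice shows that, for $y<y'$,
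\begin{equation}\label{eq:mono}
\Delta_y(z)-\Delta_{y'}(z)\ \text{ is nondecreasing as $z$ moves to the right in }D_y\cap D_{y'}.
\end{equation}

Fix finitely many values of $y$, no two of which differ by $T$, and let $\Delta$ be the vector of their deficiencies. Fix a time $t$ and let $z=[x,t]$ move from left to right. Then $\Delta(z)$ is piecewise constant. It changes only when $z$ crosses an axis-parallel line through a point of $\Pi$ or through one of the $a_y,b_y$. For almost every $t$ these crossings are distinct, and each one switches a single order relation involving $z$.

At a crossing, call the side on which the relation holds \emph{open} and the other side \emph{closed}. The two values of $\Delta$ satisfy $\Delta^{\rm o}\leqslant\Delta^{\rm c}$ in every coordinate. We join them by the path
\begin{equation}\label{eq:join}
\theta\mapsto\min(\Delta^{\rm c},\Delta^{\rm o}+\theta),\qquad\theta\in[0,1],
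\end{equation}
where the minimum is taken in each coordinate. After truncating all coordinates at $1$, we obtain a continuous, piecewise linear, closed curve. We call it the \emph{slice} at time $t$.

Along \eqref{eq:join} the difference of any two coordinates is monotone. By \eqref{eq:mono}, for $y<y'$, the difference $\Delta_y-\Delta_{y'}$ is therefore nondecreasing along the part of the slice where both terms are less than $1$. We may thus define a \emph{nonnegative} measure by
$$d\Omega_{y,y'}=2\,dt\cdot\nu((r,1])\,dr\cdot\mathbf 1\{\Delta_y\vee\Delta_{y'}<r\}\,d(\Delta_y-\Delta_{y'}),$$
where $t\in(0,T)$, $r\in(0,1)$, and the last differential is taken along the slice. We put $\Omega_{y',y}=\Omega_{y,y'}$. With $\psi(s)=\int(w-s)^+\nu(dw)$, the total mass is
\begin{equation}\label{eq:omega}
\omega_{y,y'}=2\int_0^Tdt\int_{\text{slice}}\psi(\Delta_y\vee\Delta_{y'})\,d(\Delta_y-\Delta_{y'}).
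\end{equation}
For each $t$, the inner integral is at most $2$.

\subsection{The identity}
\begin{proposition}\label{prop:id}
Let $y_1,\dots,y_k$ be distinct, with no two differing by $T$, and let $G=(G_{y_1},\dots,G_{y_k})$. Let $F\in C^1(\R^k)$ be such that $F$ and $\nabla F$ have polynomial growth. Then $y\mapsto\EE[F(G)G_y]$ is locally Lipschitz, and for almost every $y$,
$$\frac d{dy}\EE[F(G)G_y]=-\sum_{i=1}^k\sgn(y-y_i)\ \EE\int\partial_iF\big(G+(r-\Delta)^+\big)\,d\Omega_{y_i,y}.$$
Here $(r-\Delta)^+$ is the vector with entries $(r-\Delta_{y_j})^+$, $1\leqslant j\leqslant k$.
\end{proposition}
\begin{proof}
The difference $|G_{y+\delta}-G_y|$ is at most the number of points in $D_y\triangle D_{y+\delta}$. This gives the Lipschitz property. Now fix $y$ such that no $y-y_i$ belongs to $\{0,\pm T\}$.

Let $(h_1,\dots,h_k,h)$ be the passage times $(G_{y_1},\dots,G_{y_k},G_y)$ in the configuration $\Pi+z$, where $z=[x,t]$ has weight $w$. As $x$ increases, this vector jumps at the crossings described above. The image of the slice under the map $\Delta\mapsto(G,G_y)+(w-\Delta)^+$ is a closed curve $\Gamma_{t,w}$ through its successive values. At a crossing with open and closed values $\mathbf h^{\rm o}$ and $\mathbf h^{\rm c}$, the curve follows
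\begin{equation}\label{eq:joinh}
\theta\mapsto\max(\mathbf h^{\rm c},\mathbf h^{\rm o}-\theta).
\end{equation}
This path depends only on the two vectors $\mathbf h^{\rm o},\mathbf h^{\rm c}$. We evaluate
$$\mathcal E=2\int_0^Tdt\int\nu(dw)\ \EE\oint_{\Gamma_{t,w}}F(h_1,\dots,h_k)\,dh$$
in two ways.

\textbf{Step (1): summing over crossings.} A line through $a_{y_i}$ or $b_{y_i}$ contributes nothing, since $h$ does not change there.

Next consider the lines through points $z'=[x',t']$ of $\Pi$. Let $J(z,z')$ be the expected integral of $F\,dh$ along \eqref{eq:joinh}, in the configuration $\Pi+z+z'$, when $z$ crosses a line through $z'$ from left to right. By the Mecke formula, these lines contribute
$$4\sum_{\pm}\int J(z,z')\,dx'\,dt'\,dt\,\nu(dw)\,\nu(dw'),\qquad x=x'\pm|t-t'|.$$
The integral converges absolutely, because $J$ is bounded and vanishes unless both points are in $D_y$. The measure is invariant under exchanging $z$ and $z'$. Moving $z'$ to the right across the line through $z$ switches the same order relation as moving $z$ to the right, but in the opposite direction. So the same path \eqref{eq:joinh} is traversed backwards, and $J(z',z)=-J(z,z')$. The total contribution of these lines is zero.

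The boundary of $D_y$ remains. There $h_1,\dots,h_k$ do not change, so a crossing contributes $F$ times the jump of $h$. Now $D_{y+\delta}$ is obtained from $D_y$ by removing a strip of width $\delta$ along its left boundary and adding one along its right boundary. Configurations with two or more points in the strips contribute $O(\delta^2)$ to $\EE[F(G)(G_{y+\delta}-G_y)]$. By the Mecke formula, those with one point contribute $-\delta\mathcal E+o(\delta)$. Thus
$$\frac d{dy}\EE[F(G)G_y]=-\mathcal E .$$

\textbf{Step (2): Stokes' formula.} The curves $\Gamma_{t,r}$, $0\leqslant r\leqslant w$, sweep out a piecewise linear surface, and $\Gamma_{t,0}$ is a single point. Let $s$ parametrize the slice. On this surface,
$$\partial_rh_i\,\partial_sh-\partial_sh_i\,\partial_rh=\mathbf 1\{\Delta_{y_i}\vee\Delta_y<r\}\ \partial_s(\Delta_{y_i}-\Delta_y)$$
almost everywhere. Therefore
$$\oint_{\Gamma_{t,w}}F\,dh=\sum_i\int_0^wdr\int_{\text{slice}}\partial_iF\big(G+(r-\Delta)^+\big)\mathbf 1\{\Delta_{y_i}\vee\Delta_y<r\}\,d(\Delta_{y_i}-\Delta_y).$$
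Integrating over $w$ and $t$ and comparing with Step (1) proves the proposition.
\end{proof}

The sets $D_0$ and $D_T$ are disjoint, so $G_0$ and $G_T$ are independent. Taking $k=1$ and $F=\varphi$, we obtain
\begin{equation}\label{eq:stein}
\EE\big[\varphi(G_0)(G_0-M(T))\big]=\int_0^Tdy\ \EE\int\varphi'\big(G_0+(r-\Delta_0)^+\big)\,d\Omega_{0,y}.
\end{equation}
The case $\varphi(h)=h$ and $T=n$ is \eqref{eq:var}.

\section{Meeting points of geodesics}\label{sec:omega}
Set
$$N=\lfloor\lambda^5\rfloor,\qquad\eta=(100N^2\ell)^{-1},\qquad\ell_1=10N\ell .$$
All three lie between $\lambda^{-C}$ and $\lambda^C$. A point is \emph{interior} if it lies in the closure of $D_0$ and its time is in $[\ell_1,T-\ell_1]$.

\subsection{Making room at a point}
The next lemma opens an empty square next to a given point without changing any near-geodesic.

\begin{lemma}\label{lem:room}
For every interior point $z$ there is a family of at most $\lambda^C$ measure-preserving bijections of $\R^2$, depending on $z$ by translation, each of which fixes all points $z'\geqslant z$. For every configuration $\Pi\in\cR_1$, some member $\Phi$ of the family has the following properties.
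\begin{enumerate}
\item $\Phi(\Pi)\in\cR_4$.
\item For $|y|\leqslant T$, the map $\Phi$ is a weight-preserving bijection from the near-geodesics of $G_y$ in $\Pi$ to those in $\Phi(\Pi)$. In particular $G_y$ is unchanged.
\item If $z'\in\Pi$ is within distance $\ell$ of $z$ and $z'<z$, then $\Phi(z')<z-(\eta,\eta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $z=(0,0)$ for notation. We describe a first stage that works for any configuration with at most $2N$ points in every rectangle of area at most $1$. The rectangle
$$\big(-(2N+1)\eta,0\big)\times\big(-2(2N+2)\ell,\,2(2N+2)\ell\big)$$
has area less than $1$. So there are $i\in\{0,\dots,2N\}$ and $j,j'\in\{1,\dots,2N+1\}$ for which this rectangle contains no point with
$$u\in(-(i+1)\eta,-i\eta),\qquad\text{or}\quad v\in(2j\ell,2(j+1)\ell),\qquad\text{or}\quad v\in(-2(j'+1)\ell,-2j'\ell).$$
Let $V=(-2j'\ell,2j\ell)$. Translate $(-i\eta,0)\times V$ by $(-\eta,0)$, and translate the empty column $(-(i+1)\eta,-i\eta)\times V$ by $(i\eta,0)$. Up to a null set, this is a measure-preserving bijection determined by $(i,j,j')$.

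A moved point can overtake an unmoved one only if the latter has $u\in(-(i+1)\eta,0)$. Such a point lies beyond one of the two empty bands, so it is at distance at least $2\ell$ from every moved point. Hence the order of the coordinates is preserved for all pairs at distance less than $2\ell$. After the move, every point with $u<0$ and $|v|<2\ell$ has $u<-\eta$.

The second stage is the same with $u$ and $v$ exchanged. Let $\Phi$ be the composition. It fixes the points $z'\geqslant z$ and satisfies (3). It moves at most $3N$ points of $\Pi$, each by at most $\eta$ in each coordinate, which gives (1).

Near-geodesics in both $\Pi$ and $\Phi(\Pi)$ have steps of length at most $\ell$. The moved points are more than $2\ell$ away from $a_y$ and $b_y$. So $\Phi$ and $\Phi^{-1}$ both send near-geodesics to chains of the same weight, which gives (2).
\end{proof}

\subsection{The upper bound}
For $y>2\ell_1$, let $\cI_y$ be the event that every geodesic for $G_0$ shares a point of $\Pi$ with every geodesic for $G_y$. For $y\leqslant2\ell_1$, let $\cI_y$ be the sure event.

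\begin{proposition}\label{prop:up}
Let $0<y<T$, let $\chi\geqslant0$ be continuous, and put $\chi^*(h)=\sup_{|d|\leqslant8}\chi(h+d)$. Then
$$\EE\big[\chi(G_0)\,\omega_{0,y}\,;\cR_1\big]\leqslant\lambda^C\,\EE\big[\chi^*(G_0)\,;\cI_y\big].$$
\end{proposition}
\begin{proof}
Call a crossing \emph{active} if it contributes a positive amount to \eqref{eq:omega}. Then $\omega_{0,y}$ is at most $4$ times the Lebesgue measure of the set of times with an active crossing. Active crossings lie in the closure of $D_0\cap D_y$, so their times lie in $[y/2,T-y/2]$. Those that are not interior therefore occur only when $y\leqslant2\ell_1$, and they contribute at most $8\ell_1$. It remains to treat the interior ones.

\textbf{Step (1): the structure of an active crossing.} Work on $\cR_1$. If a crossing on a line through an endpoint is active, it lies in the rectangle spanned by the first or last step of a near-geodesic, so it is not interior. An interior active crossing $z$ thus lies on one of the four half-lines issuing from some $q\in\Pi$. We treat the half-line
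$$z=(u_q,v),\qquad v<v_q .$$
The other three are handled in the same way, after exchanging the coordinates or reversing their order.

Let $z^{\rm o}$ and $z^{\rm c}$ be points immediately on the open and closed sides of $z$. The same points of $\Pi$ precede both. So for $i\in\{0,y\}$,
$$d_i:=\Delta_i^{\rm c}-\Delta_i^{\rm o}=L(z^{\rm o},b_i)-L(z^{\rm c},b_i).$$
By \eqref{eq:join}, activity means that $\{0,y\}=\{i,j\}$ with $d_i>d_j$, $\Delta_i^{\rm o}<1$ and $\Delta_j^{\rm c}<1$. Let $\pi_i$ be a best chain for $G_i$ passing through $z^{\rm o}$, and let $\pi_j$ be a best chain for $G_j$ passing through $z^{\rm c}$. Both are near-geodesics.

They have no common point after $z$. Indeed, exchanging tails at such a point would give $d_j\geqslant d_i$. Moreover $d_i>0$, so $q$ is the first point of $\pi_i$ after $z$, and hence $v_q-v\leqslant\ell$.

\textbf{Step (2): forks.} Call a set $\mathsf c$ of eight points of a configuration a \emph{fork} if it has diameter at most $1$ and satisfies the following.
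\begin{itemize}
\item[(a)] Every near-geodesic for $G_0$ or $G_y$ contains at least five points of $\mathsf c$.
\item[(b)] Some near-geodesic for $G_0$ and some near-geodesic for $G_y$ have no common point at a time later than all of $\mathsf c$.
\end{itemize}
By (a), the existence of a fork implies $\cI_y$. One fork cannot lie entirely later than another: the pair of chains in (b) for the earlier fork would share a point of the later one, by (a). Also, every fork meets a fixed geodesic. So all forks lie in a single ball of radius $10$. On $\cR_5$ there are therefore at most $\lambda^C$ of them.

Let $\mathcal C_z$ be the set of increasing sequences of eight points in the open square with corners $z-(\eta,\eta)$ and $z$, all with weights at least $1/2$. Its measure under the intensity of $\Pi$ is
$$\eta^{16}(8!)^{-2}\nu([1/2,1])^8\geqslant\lambda^{-C}.$$
Let $z$ be as in Step (1), let $\Phi$ be given by Lemma \ref{lem:room}, and let $\mathsf c\in\mathcal C_z$ have total weight $W$. We claim that $\mathsf c$ is a fork of $\Phi(\Pi)+\mathsf c$.

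By Lemma \ref{lem:room}, all of $\mathsf c$ can be inserted into both $\Phi(\pi_0)$ and $\Phi(\pi_y)$. So for $i\in\{0,y\}$ the new passage time lies in $(G_i+W-1,G_i+W]$. The two enlarged chains are near-geodesics, which gives (b). Any near-geodesic in the new configuration has weight greater than $G_i+W-2$, of which at most $G_i$ comes from outside $\mathsf c$. It therefore misses at most three points of $\mathsf c$, which gives (a). The new configuration lies in $\cR_5$, and $G_0$ has changed by at most $8$.

\textbf{Step (3): counting.} Let $\mathcal Q$ be the expectation, on $\cR_1$, of $\chi(G_0)$ times the total length of the interior active crossings on half-lines of the type in Step (1). By the Mecke formula,
$$\mathcal Q=\int dq\int_{v_q-\ell}^{v_q}dv\ \EE\Big[\chi(G_0)\mathbf 1\{\cR_1,\ z\text{ is interior and active}\}\Big],$$
where $z=(u_q,v)$ and the expression in brackets is evaluated in $\Pi+q$. For fixed $q$ and $v$, each map $\Phi$ of Lemma \ref{lem:room} fixes $q$ and preserves the law of $\Pi$. Sum over the maps and average over $\mathsf c\in\mathcal C_z$. By Step (2),
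$$\mathcal Q\leqslant\lambda^C\int dq\int_{v_q-\ell}^{v_q}dv\int_{\mathcal C_z}d\mathsf c\ \EE\Big[\chi^*(G_0)\mathbf 1\{\cR_5,\ \mathsf c\text{ is a fork}\}\Big],$$
where the brackets are now evaluated in $\Pi+q+\mathsf c$.

Apply the Mecke formula again, to $q$ and $\mathsf c$. The integrals become a sum over forks $\mathsf c$, a sum over points $q$ within distance $2\ell$ of $\mathsf c$, and an integral over an interval of values $v$ of length at most $\eta$. On $\cR_5$ both sums have at most $\lambda^C$ terms, and they are empty off $\cI_y$. This proves the proposition.
\end{proof}

\subsection{The lower bound}
Let $\cJ_y$ be the event that some geodesic for $G_0$ contains a point $p\in\Pi$ with $\Delta_y(p)\leqslant1/4$.

\begin{proposition}\label{prop:low}
Let $4\ell_1\leqslant y<T$, and let $\mathcal A$ be an event determined by finitely many $G_{y'}$ with $|y'|\leqslant T$. Then
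$$\EE[\omega_{0,y}\,;\mathcal A]\geqslant\lambda^{-C}\,\PP(\mathcal A\cap\cJ_y\cap\cR_1).$$
\end{proposition}
\begin{proof}
Fix $s\in(1/4,1/2)$. Call $q\in\Pi$ an \emph{$s$-exit} if some geodesic for $G_0$ has consecutive points $p<q$ with $\Delta_y(p)\leqslant s<\Delta_y(q)$. Call it \emph{wide} if $p$ can be chosen with $u_q-u_p\geqslant\eta$. Let $K_s$ be the number of wide $s$-exits.

On $\cR_1$, the last point of a geodesic for $G_0$ is within $\ell$ of $b_0$, so it lies outside $D_y$. Hence an $s$-exit exists on $\cJ_y\cap\cR_1$. It is interior, because $p\in D_0\cap D_y$ and $y\geqslant4\ell_1$.

Apply Lemma \ref{lem:room} at $z=q$. The resulting map fixes $q$, preserves $\mathcal A$, and turns $q$ into a wide $s$-exit. Using the Mecke formula before and after this map, and summing over the family, we get
\begin{equation}\label{eq:exits}
\PP(\mathcal A\cap\cJ_y\cap\cR_1)\leqslant\lambda^C\,\EE[K_s\,;\mathcal A\cap\cR_5].
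\end{equation}

Let $q$ be a wide $s$-exit with predecessor $p$. In the open rectangle with corners $p$ and $q$ we have $\Delta_0=0$. By \eqref{eq:mono}, $\Delta_y$ is nonincreasing in $u$ and nondecreasing in $v$ there. This remains true where $\Delta_y$ is infinite. So $\Delta_y\leqslant s$ next to the bottom side of the rectangle, and $\Delta_y>s$ next to the top side. The two regions are separated by an up-right staircase that runs from the left side to the right side. It spans a time interval of length at least $\eta/2$. At almost every time in this interval, the slice passes through $(\Delta_0,\Delta_y)=(0,s)$.

Let $\mathcal T_s$ be the set of all times at which the slice passes through $(0,s)$. At a given time, $\Delta_0-\Delta_y$ crosses the level $-s$ at only one position. On $\cR_5$, at most $\lambda^C$ points $q$ lie within $\ell$ of that position. Therefore $|\mathcal T_s|\geqslant\lambda^{-C}K_s$ on $\cR_5$. By \eqref{eq:omega},
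$$\omega_{0,y}\geqslant2\psi(1/2)\int_{1/4}^{1/2}|\mathcal T_s|\,ds,$$
and $\psi(1/2)>0$. Together with \eqref{eq:exits}, this proves the proposition.
\end{proof}

\section{The exponents}\label{sec:exp}

\subsection{Upper bounds}
\begin{proposition}\label{prop:mom}
Let $p=\lceil\lambda^2\rceil$. For all $T\leqslant n$,
$$\|L_T-M(T)\|_{2p}\leqslant\lambda^C(1+T)^{1/3}.$$
\end{proposition}
\begin{proof}
Let $\sigma(T)$ be the left side, let $\sigma^*(T)=\sup_{T'\leqslant T}\sigma(T')$, and put $Y=G_0-M(T)$. Apply \eqref{eq:stein} with $\varphi(h)=(h-M(T))^{2p-1}$.

Off $\cR_1$ we use $\omega_{0,y}\leqslant4n$. By \eqref{eq:conc}, Lemma \ref{lem:rough} and the Cauchy--Schwarz inequality, this part is at most $(Cn)^{2p+3}e^{-\lambda^4/2}\leqslant1$. On $\cR_1$ we use Proposition \ref{prop:up} and then H\"older's inequality:
\begin{equation}\label{eq:holder}
\sigma(T)^{2p}\leqslant1+\lambda^C\int_0^T\EE\big[(|Y|+9)^{2p-2};\cI_y\big]dy\leqslant1+\lambda^C(\sigma(T)+9)^{2p-2}\int_0^T\PP(\cI_y)^{1/p}dy .
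\end{equation}

Let $y>\max(2\ell_1,\sqrt{2T})$. On $\cI_y$, exchanging tails at a common point gives
$$G_0+G_y\leqslant L(a_0,b_y)+L(a_y,b_0).$$
The mean of the left side exceeds that of the right side by $2M(T)-2M(\sqrt{T^2-y^2})$. By Lemma \ref{lem:mean} this is at least $cy^2/T$. Markov's inequality gives $\PP(\cI_y)^{1/p}\leqslant(C\sigma^*(T)T/y^2)^2$. Hence
$$\int_0^T\PP(\cI_y)^{1/p}dy\leqslant2\ell_1+C\sqrt{(1+\sigma^*(T))T}.$$

If $\sigma(T)\geqslant9p$, then $(\sigma(T)+9)^{2p-2}\leqslant e^2\sigma(T)^{2p-2}$, and we may divide \eqref{eq:holder} by $\sigma(T)^{2p-2}$. So in all cases
$$\sigma(T)^2\leqslant\lambda^C\Big(1+\sqrt{(1+\sigma^*(T))T}\Big).$$
The right side is nondecreasing in $T$, so it also bounds $\sigma^*(T)^2$. Solving for $\sigma^*(T)$ gives the claim.
\end{proof}

We now repeat the proof of Lemma \ref{lem:rough} with Proposition \ref{prop:mom} in place of \eqref{eq:conc}. From \eqref{eq:double} we get $M(2\tau)-2M(\tau)\leqslant\tau^{1/3}(\log\tau)^C$ for large $\tau$. Then \eqref{eq:tele} gives the upper bound in Theorem \ref{thm:main}(2).

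Next apply Proposition \ref{prop:mom} with $30n$ in place of $n$. A passage time between two points of $\mathbb B$ deviates from its mean by more than $e$ times the bound of that proposition with probability at most $e^{-2\lambda^2}$. The grid argument gives a constant $C_0$ such that
\begin{equation}\label{eq:sharp}
\cS=\{\Pi\text{ is }(\lambda^{C_0},1/3)\text{-regular}\}\qquad\text{satisfies}\qquad\PP(\cS^c)\leqslant e^{-\lambda^2}.
\end{equation}
Proposition \ref{prop:mom}, \eqref{eq:sharp} and Lemma \ref{lem:slope}(2) give all the upper bounds in Theorem \ref{thm:main}.

\subsection{Lower bounds}\label{sec:lower}
We prove the lower bounds for $L_\tau$ as $\tau\to\infty$. We first show that very long geodesics have diffusive increments, and then compare these increments with passage times of length $\tau$.

Let $C_1$ be a large constant, to be chosen in Step (3), and set
$$y=\tau^{2/3}(\log\tau)^{-C_1},\qquad m=\sqrt{\tau^2+y^2/4}.$$
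Choose $n=2^km\in[\tau^3,2\tau^3]$ with $k$ an integer, and take $T=n$. Then $\lambda$ is comparable to $\log\tau$. Put $X=G_y-G_0$. The other constants in this subsection do not depend on $C_1$.

\textbf{Step (1): long parallel geodesics nearly meet.} We claim that $\PP(\cJ_x)\to1$, uniformly in $0<x\leqslant y$.

On $\cS\cap\cR_1$, the geodesics for $G_0$ and $G_x$ have positions in $[-w_n,w_n]$, where $w_n=n^{2/3}\lambda^C$. They contain points $p$ and $p'$, respectively, with times within $\ell$ of $n/2$. Both points lie to the right of $z_-=[-2w_n,n/2]$ and to the left of $z_+=[2w_n,n/2]$. Let $Z=\Delta_0-\Delta_x$. Then $Z(p)=-\Delta_x(p)$ and $Z(p')\geqslant0$. By \eqref{eq:mono},
$$\Delta_x(p)\leqslant Z(z_+)-Z(z_-).$$
By \eqref{eq:gap}, the right side has mean at most $Cw_ny/n\leqslant\lambda^C\tau^{-1/3}$. This proves the claim.

\textbf{Step (2): $X$ is not concentrated.} We have $\EE X=0$. By Propositions \ref{prop:id} and \ref{prop:up} and Lemma \ref{lem:rough},
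$$\EE X^2=2\int_0^y\EE\,\omega_{0,x}\,dx\leqslant\lambda^Cy .$$
For $\delta\geqslant1$, let $\varphi\in C^1$ be nondecreasing, with $|\varphi|\leqslant\delta+2$, $\varphi'\leqslant1$, and $\varphi'=1$ on $[-\delta-1,\delta+1]$. Apply Proposition \ref{prop:id} to $F=\varphi(G_y-G_0)$. For $0<x<y$, the two terms in the derivative of $\EE[FG_x]$ are both nonnegative, and the argument of $\varphi'$ is within $1$ of $X$. Keeping one of the terms gives
$$\EE[\varphi(X)X]\geqslant\int_0^y\EE\big[\omega_{0,x}\,;|X|\leqslant\delta\big]dx .$$
The left side is at most $(\delta+2)\lambda^C\sqrt y$. By Proposition \ref{prop:low} and Step (1), the right side is at least $\lambda^{-C}y\,\big(\PP(|X|\leqslant\delta)-o(1)\big)$. So there is a constant $C_2$ such that
\begin{equation}\label{eq:ball}
\PP(|X|\leqslant\delta)\to0\qquad\text{for }\delta=\sqrt y\,\lambda^{-C_2}.
\end{equation}

\textbf{Step (3): passing to length $\tau$.} Define
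$$I(x)=L([x,n-m],b_y)-L([x,n-m],b_0),\qquad I'(x)=L(a_y,[x,m])-L(a_0,[x,m]).$$
By Lemma \ref{lem:slope}(1), on $\cS$ every geodesic from $a_0$ or $a_y$ to $b_0$ or $b_y$ has position in $[-w,w]$ at the times $m$ and $n-m$, where $w=m^{2/3}\lambda^C$. By \eqref{eq:quad}, $I$ and $I'$ are nondecreasing on $[-w,w]$.

Following the geodesic from $a_y$ to $b_y$ until time $n-m$ shows that $L(a_y,b_y)-L(a_y,b_0)\leqslant I(w)$. Following the geodesic from $a_y$ to $b_0$ gives the lower bound $I(-w)$. Arguing in the same way at the other end, we have on $\cS$
$$I(-w)\leqslant L(a_y,b_y)-L(a_y,b_0)\leqslant I(w),\qquad I'(-w)\leqslant L(a_y,b_0)-L(a_0,b_0)\leqslant I'(w).$$
The two middle terms add up to $X$. By \eqref{eq:gap}, each of the two intervals has mean length at most $Cwy/m$. Choose $C_1$ so large that $wy/m=o(\delta)$ and $y^2/\tau=o(\delta)$.

Let $U=I(y/2)+I'(y/2)$. Then $(X-U)/\delta\to0$ in probability, and \eqref{eq:ball} gives
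\begin{equation}\label{eq:U}
\PP(|U|>\delta/2)\to1,\qquad\delta\geqslant\tau^{1/3}(\log\tau)^{-C_3},
\end{equation}
for some constant $C_3$.

\textbf{Step (4): conclusion.} By the choice of $m$, the variable $U$ is the sum of two independent terms, each a difference of two variables with the law of $L_\tau$. So $\EE U=0$ and $\EE U^2\leqslant8\Var L_\tau$. With \eqref{eq:U}, this gives the lower bound in Theorem \ref{thm:main}(1).

If an interval of length $\delta/4$ contained $L_\tau$ with probability at least $4/5$, then we would have $\PP(|U|\leqslant\delta/2)\geqslant1/5$. This contradicts \eqref{eq:U} and completes the proof of (4).

For (2), consider chains from $[y/2,-m]$ to $[y/2,m]$ that pass through $[0,0]$, and those that pass through $[y,0]$. The two optimal weights both have mean $2M(\tau)$, and their difference has the law of $U$. Hence
$$2M(\tau)+\tfrac12\EE|U|\leqslant M(2m)\leqslant2\gamma m\leqslant2\gamma\tau+Cy^2/\tau .$$
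By \eqref{eq:U} and the choice of $C_1$, we get $\gamma\tau-M(\tau)\geqslant c\delta$.

For (3), let $n$ be any large number and take $T=n$. Suppose that $\cI_x$ occurs with $x>2\ell_1$. Then, for at least one of $G_0$ and $G_x$, every geodesic strays at least $x/2$ in position from the segment joining its endpoints. So $\PP(\cI_x)\leqslant2\PP(W_n^-\geqslant x/2)$. By \eqref{eq:var} and Proposition \ref{prop:up},
$$\Var L_n\leqslant\lambda^C(1+\EE W_n^-).$$
The lower bound in (3) now follows from that in (1). This completes the proof of Theorem \ref{thm:main}. \qed

\section{The half-quadrant}\label{sec:half}
We prove Theorem \ref{thm:half}. The boundary is the line $x=0$. We write $H(a,b)$ for the half-plane passage time between two points $a<b$.

\subsection{On the diagonal}
Work on the event $\cS$ of \eqref{eq:sharp}, and let $K$ be a large constant. For the times $t=n/2,n/4,\dots$ with $t\geqslant\lambda^{3K+1}$, take the vertices $[\lambda^Kt^{2/3},t]$ and $[\lambda^Kt^{2/3},n-t]$. Join consecutive vertices by geodesics for $L$.

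The segments between consecutive vertices have slopes $o(1)$. By Lemma \ref{lem:slope}(2), the geodesics stay in $\{x>0\}$ if $K$ is large. A piece of duration $t$ has weight at least $\gamma t-\lambda^Ct^{1/3}$. Concatenating the pieces gives
\begin{equation}\label{eq:dir}
H(n,n)\geqslant\gamma n-\lambda^Cn^{1/3}\qquad\text{on }\cS,
\end{equation}
for every $\alpha\geqslant0$. In particular $\lim\EE H(n,n)/n\geqslant\gamma$.

If the boundary is unpinned, superadditivity gives $\EE H(n,n)\leqslant\gamma n$. Hence
$$\EE|H(n,n)-\gamma n|\leqslant2\,\EE(\gamma n-H(n,n))^+,$$
and \eqref{eq:dir} gives the first claim of part (1). If $\alpha=0$, then $H(n,n)\leqslant L_n$. So the boundary is unpinned, and the second claim follows from Theorem \ref{thm:main}(2).

\subsection{Away from the diagonal}
The concentration bound \eqref{eq:conc} also holds for $H(s,s)$, with different constants, and $\EE H(s,s)\leqslant\gamma s$. So, outside an event of probability $e^{-\lambda^3}$, we may assume that $\cR_1$ holds and that
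$$H(s,s)\leqslant\gamma s+\lambda^5(1+s)^{1/2}\qquad\text{for all }s\leqslant n.$$
Let $b=(n,\kappa n)$. The segment from the origin to $b$ has slope $v=(1-\kappa)/(1+\kappa)\in(0,1)$.

Suppose that $a$ is on the boundary and that the segment $ab'$ has slope in $[v/4,(1+v)/2]$. By Lemma \ref{lem:slope}(1), a geodesic for $L(a,b')$ stays in $\{x>0\}$ after an initial piece of duration $C\ell$. By regularity this piece has weight at most $C\ell$. Therefore
\begin{equation}\label{eq:leave}
H(a,b')\geqslant L(a,b')-C\ell .
\end{equation}

Take a geodesic for $H(0,b)$. Let $a=[0,s]$ be its last point on the boundary, with $s=0$ if there is none. Let $b'$ be a later point of this curve such that the segment $0b'$ has slope in $[v/4,(1+v)/2]$. Then
$$H(0,b')\leqslant H(s,s)+L(a,b')+C.$$
On the other hand $\tau(0,b')\geqslant s+\tau(a,b')+cs$, because the derivative of $\tau([0,r],b')$ in $r$ is at most $-(1-v^2/16)^{-1/2}$. Combining these inequalities with \eqref{eq:leave} and regularity, and writing $t'$ for the time of $b'$, we get
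\begin{equation}\label{eq:last}
s\leqslant C\lambda^5\sqrt{t'}+C\ell .
\end{equation}

Taking $b'=b$ shows that $s=o(n)$, so the segment $ab$ has slope $v+o(1)$. Suppose that $s\geqslant\ell^2$. By \eqref{eq:leave}, the part of the geodesic after $a$ has weight at least $L(a,b)-C\ell$. Apply Lemma \ref{lem:slope}(1) to it with $A=C\ell$. We find a point $b'$ on it, with time in $[2s,3s]$, such that $ab'$ has slope $v+o(1)$. For this point, \eqref{eq:last} reads $s\leqslant C\lambda^5\sqrt s+C\ell$, which is impossible. So $s<\ell^2$, and
$$L(0,b)-C\ell\leqslant H(0,b)\leqslant L(0,b)+C\ell^2 .$$

This is the first claim of part (2). The exceptional event contributes $o(1)$ to the second moment of $H(0,b)-L(0,b)$. Since $L(0,b)$ has the law of $L_{n\sqrt\kappa}$, the variance bounds follow from Theorem \ref{thm:main}(1). \qed

\end{document}
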